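# Parallel tempering is stretched-exponentially slow in equilibrium in the mean-field spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations by Yucesoy, Machta, and Katzgraber showed that spin-glass samples with a broad overlap distribution tend to have long parallel tempering autocorrelation times. We prove a sample-by-sample inequality of this kind for the Sherrington-Kirkpatrick model at every temperature below the transition. It implies that, for a typical sample of $N$ spins, the equilibrium autocorrelation time of the overlap is at least $\exp(N^c)$ for some $c>0$. This holds for every ladder of polynomially many temperatures and every exchange rule, even if both are tuned to the sample. Over the same time the coldest replica stays within $N^{-c}$ of its initial temperature, so it makes no round trip.

## I. INTRODUCTION

Parallel tempering [1] is the standard method for equilibrating spin glasses. A cold replica is meant to avoid a free-energy barrier by traveling to high temperature and back. In landscapes with a few wells this reduces exponential times to power laws [2]. Here we show that no reduction to power laws occurs in the Sherrington-Kirkpatrick (SK) model, the infinite-range version of the Edwards-Anderson (EA) spin glass. Our main result bounds the autocorrelation time of an individual sample from below in terms of its overlap distribution.

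Yucesoy, Machta, and Katzgraber [3] discovered this connection numerically in the three-dimensional EA model. For up to 1000 spins they found that the autocorrelation time of the overlap is correlated with the weight $I_J(q_0)$ of small overlaps, and that samples with a large weight were never fast. Later simulations linked slow tempering to temperature chaos [4]. Such data cannot determine how the time grows in large systems.

Rigorous slowdown results for tempering concern first-order transitions and narrow modes [5]. For spin glasses, dynamical lower bounds are known at a single temperature [6,7]. The closest to ours is Ref. [8], which proves that SK heat-bath dynamics from a typical equilibrium state needs time $\exp(N^{1/10000})$. It leaves open an escape through other temperatures, which is what parallel tempering is designed to provide. Aronow and Lopatto [9] proved ultrametricity and temperature chaos for the SK model as limiting statements. These do not control the rare configurations met in a long run.

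We prove versions of both properties with polynomially small errors and stretched-exponentially small exceptional weight, and use them to close that escape. Ultrametricity forces a moving replica to keep its overlap with its initial state. Temperature chaos then prevents its temperature from changing.

Several ideas are borrowed. We bound a Franz-Parisi potential [10], representing each reference state by many replicas as in Refs. [9,11]. Our martingale comparison is related to Mourrat's form of the Parisi formula [12]. Reading the temperature from the law of the local magnetization is an idea of Ref. [9]. The halving argument in Sec. III E comes from hyperbolic geometry [13]. Lemma 5 is a variant of the coverage step of Ref. [8], and the Appendix adapts its finite-size estimate.

Section II defines the model, algorithm, and observables. Section III states and proves the result, and Sec. IV discusses its scope.

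## II. MODEL AND METHODS

### A. The Sherrington-Kirkpatrick spin glass

A configuration $x\in\{\pm1\}^N$ has energy $-H(x)$, where

$$H(x)=(2N)^{-1/2}\sum_{i,j=1}^N J_{ij}x_ix_j$$

and the $J_{ij}$ are independent standard Gaussians. The Gibbs measure at inverse temperature $b$ is $G_b=e^{bH}/Z_b$, and the transition is at $b=1$. For vectors in $\mathbb R^N$ we write $R(x,y)=x\cdot y/N$. Thus $\mathbb E H(x)H(y)=NR(x,y)^2/2$.

### B. Parallel tempering Monte Carlo

Fix $0<\beta_{\min}\le1<\beta$. A *ladder* is a sequence $\beta_{\min}\le\beta_1\le\dots\le\beta_K=\beta$, with one replica on each rung.

An *elementary move* is a Markov transition that preserves $\prod_kG_{\beta_k}$ and either changes at most one spin of one replica or permutes the replicas. A *sweep* consists of at most $2KN$ such moves. Their order follows a fixed, possibly random, rule that does not look at the spins. This includes the scheme of Ref. [3] and nonreversible exchange schedules. The ladder and the moves may depend on $J$. All runs start in equilibrium.

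### C. Observables

#### 1. Overlap distributions

We run two independent ladders for the same sample and let $q$ be the overlap of their coldest replicas. Following Ref. [3], $I_J(q_0)$ is the equilibrium probability that $|q|\le q_0$. We measure the breadth of the overlap distribution by

$$\rho_J=\min\{I_J(q_0),\,1-I_J(2q_0)\}.$$

#### 2. Characteristic time scales

Let $\Gamma(t)$ be the normalized autocorrelation function of $|q|$, and let $\overline{|q|}$ be its average over $W$ sweeps. The integrated autocorrelation time for that run length is

$$\tau_W=\frac12+\sum_{t=1}^{W-1}\Big(1-\frac tW\Big)\Gamma(t)=\frac{W\,\mathrm{Var}\,\overline{|q|}}{2\,\mathrm{Var}\,|q|}.\tag{1}$$

Its limit as $W\to\infty$ is the time $\tau^{|q|}_{\rm int}$ of Ref. [3]. For a reversible sweep, the spectral decomposition of $\Gamma$ gives $\tau^{|q|}_{\rm int}\ge\tau_W-1/2$ for all $W$.

### D. The Parisi solution

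Let $\mu=\mu_b$ denote the Parisi measure and also its distribution function, with $\mu(t)=1$ for $t\ge1$. Let $\Phi(t,h)$ solve

$$\partial_t\Phi+\tfrac12(\Phi''+\mu\Phi'^2)=0,\qquad \Phi(t,h)=\log2\cosh bh+\tfrac{b^2}2(1-t)\quad(t\ge1),$$

where primes denote $h$ derivatives. The Parisi free energy is

$$\mathcal P(b)=\Phi(0,0)-\frac{b^2}2\int_0^1t\mu(t)\,dt,$$

and $\mu_b$ minimizes this expression.

Put $M=\Phi'/b$, $\kappa=M'$, and $\gamma=M''$. The Parisi diffusion is $dX=dB+b\mu M(t,X)\,dt$ with $X_0=0$, where $B$ is a Brownian motion. We write $M_t=M(t,X_t)$, and similarly $\kappa_t,\gamma_t$. Then $M_0=0$ and $dM_t=\kappa_t\,dB_t$. A tilde marks the same objects at a second inverse temperature $\tilde b$.

We use the following known facts.

**(P1)** $\mathbb E\log Z_b\le N\mathcal P(b)$ [14]. The measure $\mu_b$ is unique, hence weakly continuous in $b$, and its support contains $0$. The function $M$ is odd in $h$, satisfies $|M|\le1$, and has $h$ derivatives that are bounded uniformly for bounded $b$ [15]. Also $d\mathcal P/d(b^2)=\frac14(1-\int q^2d\mu_b)$ [16].

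**(P2)** For $b>1$ the support of $\mu_b$ is an interval $[0,q_{\rm EA}]$ with $q_{\rm EA}>0$ [17]. On it $\mathbb EM_t^2=t$, so $\mathbb E\kappa_t^2=1$. Beyond it $\mathbb E\kappa_t^2$ is nonincreasing [18]. Hence $\mathbb E\kappa_t^2\le1$ for all $t$.

**(P3)** The disorder-averaged law of the absolute overlaps $S_{ij}$ of independent Gibbs samples converges. In the limit, the law of $S_{1,n+1}$ given the overlaps of the first $n$ samples is $n^{-1}(\mu+\sum_{l=2}^n\delta_{S_{1l}})$ [9].

We also need

$$\mathbb E\log Z_b\ge N\mathcal P(b)-CN^{5/6}\quad\text{uniformly for }b\le\beta.\tag{2}$$

Polynomial rates are known at fixed temperature [8,19]. The Appendix proves the uniform version.

Set $\mathcal I=[(1+\beta)/2,\beta]$ and $\xi=\min_{b\in\mathcal I}\int q^2d\mu_b>0$. Define $a>0$ by $2a+\sqrt a=\xi/16$, and fix $0<q_0\le a/4$. Throughout, $\theta=N^{-1/8}$ and $N$ is large.

Positive constants $c,C$ depend only on $\beta,\beta_{\min},q_0$ and may change between lines. The symbol $\asymp$ means equality up to such factors. By (P1) and compactness, for each fixed $t>0$ the value $\mu_b(t)$ has a positive lower bound on $[\beta_{\min},\beta]$.

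## III. RESULTS

**Theorem.** *There is $c>0$ such that, with $\Theta=\exp(N^c)$, the following holds outside a set of samples of probability at most $1/\Theta$. For every ladder with $K\le\Theta$ and every choice of sweep:*

*(i) With probability at least $1-1/\Theta$, the replica that starts at $\beta$ remains in $[\beta-N^{-c},\beta]$ for $\Theta$ sweeps.*

*(ii) If $\rho_J\ge N^{-1/16}$, then*

$$\tau_W\ \ge\ c\,\rho_J^4\,\frac{W}{K^2}\qquad\text{for all }W\le\Theta.\tag{3}$$

By (1), a run of any length up to $\Theta$ therefore yields at most $CK^2/\rho_J^4$ effectively independent measurements of $|q|$.

**Corollary.** *If $K$ is polynomial in $N$, then with probability tending to one $\tau_{\lfloor\Theta\rfloor}\ge\Theta^{1/2}$. For reversible sweeps the same bound holds for $\tau^{|q|}_{\rm int}$.*

Sections III A–D prove the static estimates, and Secs. III E–F apply them to the dynamics.

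### A. The local magnetization determines the temperature

**Lemma 1.** *Uniformly for $b\in[\beta_{\min},\beta]$ and $t,h\ge0$,*

$$\kappa\asymp e^{-2bh},\qquad-\gamma\asymp\min(h,1)\,e^{-2bh}.\tag{4}$$

*There are coefficients $w_j(t,b)$, with $w_1\asymp1$, such that for integers $\ell\ge1$ and $h\ge C\ell$,*

$$\Big|1-M-\sum_{j=1}^\ell w_je^{-2jbh}\Big|\le e^{C\ell^2-2(\ell+1)bh}.\tag{5}$$

*Proof.* Since $M=\tanh bh$ for $t\ge1$, we may take $t\le1$. Let $\mathcal L=\partial_t+\frac12\partial_h^2+b\mu M\partial_h$. Differentiating the Parisi equation gives

$$\mathcal LM=0,\qquad(\mathcal L+b\mu\kappa)\kappa=0,\qquad(\mathcal L+3b\mu\kappa)\gamma=0.$$

Let $g$ be $\kappa(1,\cdot)$ on the line, or $-\gamma(1,\cdot)$ on $h\ge0$. In both cases $|\mathcal Lg|\le Cg$, because $|M|\le C\min(|h|,1)$. So $e^{\pm C(1-t)}g$ are upper and lower barriers. As $\gamma(t,0)=0$, the maximum principle gives (4).

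Put $z=e^{-2bh}$. Substituting $1-M=\sum w_jz^j$ into $\mathcal LM=0$ suggests the definition

$$-\dot w_j=2b^2j(j-\mu)w_j+b^2\mu j\sum_{k=1}^{j-1}w_kw_{j-k},\qquad w_j(1)=2(-1)^{j-1}.$$

Then $w_1\asymp1$, and induction gives $|w_j|\le2e^{4b^2j^2(1-t)}$. For a large $C_0$, the truncated sum $\phi=\sum_{j\le\ell}w_jz^j$ satisfies $|\phi|,|\phi'|\le1$ on $h\ge C_0\ell$.

On that half-line the remainder $E=1-M-\phi$ obeys

$$|(\mathcal L-b\mu\phi')E|\le e^{C\ell^2}z^{\ell+1}.$$

Also $|E|\le2$ at $h=C_0\ell$, and $|E|\le2z^{\ell+1}$ at $t=1$. Comparison with $\pm e^{C\ell^2(2-t)}z^{\ell+1}$, for a larger $C$, proves (5). ∎

**Lemma 2.** *Let $b,\tilde b\in[\beta_{\min},\beta]$, $s\ge0$, and $t,|\chi|\in[c,C]$. Let $X=X_t$, and let $\tilde X$ be any random variable on the same space. If*

$$\mathbb E[\kappa(t,X)-\tilde\kappa(s,\tilde X)]^2+\mathbb E[\gamma(t,X)-\chi\tilde\gamma(s,\tilde X)]^2\le\varepsilon,$$

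*then*

$$|b-\tilde b|+\mathbb E[\tilde M(s,\tilde X)-\mathrm{sgn}(\chi)M(t,X)]^2\le C\varepsilon^c.$$

*Proof.* We may assume that $\varepsilon$ is small and, by oddness, that $\chi>0$. Put $\hat M(h)=\tilde M(s,\chi h)/\chi$, $\hat X=\tilde X/\chi$, and $\hat b=\chi\tilde b$. Let $\hat\kappa=\hat M'$ and $\hat\gamma=\hat M''$, and suppress $t$. The hypothesis says that $(\kappa,\gamma)(X)$ is close to $(\hat\kappa,\hat\gamma)(\hat X)$.

*The profiles agree on a long interval.* Define $F$ by $F(\hat\kappa(h))=\hat\gamma(h)^2$, with $F=0$ above $\hat\kappa(0)$. It is Lipschitz, since $F'(\hat\kappa)=2\hat\gamma'$. Hence $\Delta=\gamma^2-F(\kappa)$ is Lipschitz and $\mathbb E|\Delta(X)|\le C\sqrt\varepsilon$.

Take $L=c_1\sqrt{\log(1/\varepsilon)}$ with $c_1$ small. The drift of $X$ is bounded. By Girsanov's theorem and Cauchy-Schwarz, $X$ lies in any given interval of length $l\le1$ inside $[0,L+1]$ with probability at least $l^2e^{-CL^2}$. Therefore $\sup_{[0,L]}|\Delta|^3\le\sqrt\varepsilon\,e^{CL^2}$. It follows that $|\Delta|\le h_0^3$ on $[0,L]$, where $h_0=\varepsilon^{1/21}$.

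On $[h_0,L]$, (4) gives $\gamma^2\ge ch_0^2$. So $\psi=\hat\kappa^{-1}\circ\kappa\ge0$ is defined there, and

$$\psi'=\gamma/\hat\gamma(\psi)=1+O(h_0).$$

By (4), $\min(\psi,1)\asymp|\hat\gamma(\psi)|/\hat\kappa(\psi)\asymp|\gamma|/\kappa$, so $\psi(h_0)\le Ch_0$. Thus $|\psi(h)-h|\le CLh_0$, and

$$|\kappa-\hat\kappa|+|M-\hat M|\le\varepsilon^{1/22}\quad\text{on }[-L,L].\tag{6}$$

*The tails fix the scale and the temperature.* Use (5) with $\ell=\lfloor c_2L\rfloor$ and $c_2$ small. On $[L/2,L]$, (6) becomes

$$E(h):=1-\chi^{-1}-\sum_{j\le\ell}w_je^{-2jbh}+\chi^{-1}\sum_{j\le\ell}\tilde w_je^{-2j\hat bh}=O(e^{-cL^2}).$$

For $0<\lambda\le1$, the operation $E(h)\mapsto E(h+1)-\lambda E(h)$ removes a term $\lambda^h$ and multiplies a term $\lambda_0^h$ by $\lambda_0-\lambda$. It at most doubles the bound, and it shortens the interval by one.

Removing all terms except the constant gives $|1-\chi^{-1}|\le e^{CL-cL^2}$. Starting again from $E$, remove all terms except the slowest decaying exponential. One multiplier has size $\asymp|b-\hat b|$, and each of the others has size at least $c$. Hence $|b-\hat b|\le e^{CL-cL^2}$. Together these give $|\chi-1|+|b-\tilde b|\le C\varepsilon^c$.

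*The fields agree.* Outside an event of probability $C\varepsilon^c$, we have $|X|\le L$, and both differences in the hypothesis are at most $\varepsilon^{1/4}$. Then (4) and (6) give $\big||\hat X|-|X|\big|\le\varepsilon^{1/50}$. If $|X|\ge h_0$, the closeness of $\gamma(X)$ and $\hat\gamma(\hat X)$ forces $X$ and $\hat X$ to have the same sign. In either case $|\hat X-X|\le C\varepsilon^{1/50}$, and (6) completes the proof. ∎

### B. Free energy of a constrained replica

Consider $d\in\{1,2\}$ groups of $n$ reference replicas at $b\in\mathcal I$, and one probe replica at $\tilde b\in[\beta_{\min},\beta]$. A *pattern* prescribes their overlaps:

- $q_j\in[2a,1]$ between distinct replicas of group $j$;
- $r\in[0,a]$ between the groups, with $r=0$ if $d=1$;
- $u_j\in[-1,1]$ between the probe and group $j$, with $\max_j|u_j|\ge q_0/2$.

Let $Z^*$ be the joint partition function restricted to tuples whose overlaps match the pattern within $3\theta$. Define

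$$\omega=|b-\tilde b|\quad(d=1),\qquad\omega=\big(\min_j|u_j|-r\big)_+\quad(d=2).$$

These measure violations of temperature chaos and of ultrametricity, respectively.

**Proposition 3.** *For $n\ge C$,*

$$\frac1N\mathbb E\log Z^*\le dn\,\mathcal P(b)+\mathcal P(\tilde b)-c\,\omega^C+C(n^{-1/2}+\theta+n^2\theta^2).$$

*Proof.* Form a tree $\mathbb T$ by gluing the intervals $[0,q_j]$ along $[0,r]$, and call its leaves $v_j$. A point $v$ has height $|v|$, and $[0,v]$ is its path from the root. We write $\int^t$ for integration over $\{|v|\le t\}$.

Run the Parisi diffusion at $b$ on $\mathbb T$, with independent Brownian increments on different branches. This defines $B_v,X_v,M_v,\kappa_v,\gamma_v$. Let $\mathcal F_t$ be their history up to height $t$.

For a step function $f$ on $\mathbb T$, put

$$p(v)=\int_{[0,v]}f,\qquad s=s(t)=\int^tf^2,\qquad s_0=s(1).$$

Call $(f,\lambda)$ *admissible* if $p(v_j)=u_j$, $\|f\|_2\le1+4/a$, and $\lambda\in[-\Lambda,\Lambda]^d$. The constant $\Lambda$ is chosen in Step 2. Admissibility implies $q_0^2/4\le s_0\le C$. Define

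$$Y=\int_{\mathbb T}f\,dX+\sum_j\lambda_jM_{v_j},$$

$$V=\mathbb E\tilde\Phi(s_0,Y)-\tilde b\sum_j\lambda_ju_j-b\tilde b\int_{\mathbb T}\mu pf-\frac{\tilde b^2}2\int_{s_0}^1s\tilde\mu(s)\,ds.$$

**Step 1: interpolation.** We show that every admissible pair satisfies

$$\frac1N\mathbb E\log Z^*\le dn\,\mathcal P(b)+V+C(n^{-1/2}+\theta+n^2\theta^2).\tag{7}$$

Index all replicas by $k,l$, with inverse temperatures $b_k$. Take a matrix path $Q$ starting at zero, with positive semidefinite increments, and a nondecreasing step function $\zeta\in[0,1]$ along it. The Guerra-Talagrand bound [8,20] states that

$$\frac1N\mathbb E\log Z^*\le\Psi-\tilde b\sum_j\lambda_ju_j+C\theta+\frac14\max\sum_{k,l}b_kb_l(R_{kl}-Q_{kl}^{\rm end})^2-\frac14\int\zeta\,d\sum_{k,l}b_kb_lQ_{kl}^2.\tag{8}$$

The maximum is over the allowed tuples. Unequal temperatures do not affect the proof, since the discarded term is a sum of squares with weights $b_kb_l$.

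Here $\Psi$ is obtained by applying $\zeta^{-1}\log\mathbb E\exp(\zeta\,\cdot)$, backward along the path, to Gaussian fields $h_k$ with covariance increments $dQ$. The terminal function is

$$\log\sum_\sigma\exp\Big(\sum_kb_kh_k\sigma_k+\tilde b\,\sigma_{\rm probe}\sum_j\frac{\lambda_j}n\sum_{k\in\text{group }j}\sigma_k\Big).\tag{9}$$

Equivalently [21], add an adapted drift to each driving Brownian motion, and maximize the mean of (9) minus the cost $\frac12\int(\text{drift})^2/\zeta$.

We choose a path with two stages.

1. Group $j$ receives the field $B$ along $[0,v_j]$, and the probe receives $\int f\,dB$. We take $\zeta=\mu(t)/n_t$, where $n_t=dn$ below height $r$ and $n_t=n$ above it.
2. Each reference replica receives a private Brownian field for $t\in[q_j,1]$, with $\zeta=\mu(t)$. If $s_0<1$, the probe receives one for $s\in[s_0,1]$, with $\zeta=\tilde\mu(s)$. These increments are merged in order of increasing $\zeta$.

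In the first stage $\zeta\le1/n$, and in the second $\zeta\ge c$. The path is therefore allowed for $n\ge C$. The calculation below works for arbitrary distribution functions, so it can be done for step approximations of $\mu,\tilde\mu$ from above and passed to the limit.

In the last integral of (8), the reference-reference entries give $-dn\frac{b^2}2\int_0^1t\mu\,dt$. The reference-probe entries give $-b\tilde b\int_{\mathbb T}\mu pf$. The first-stage probe-probe term is nonpositive and is dropped. For $s_0\le1$, the second-stage probe-probe term is the last term of $V$.

The endpoint penalty is at most $Cn^2\theta^2+\frac{\tilde b^2}4(s_0-1)_+^2$. When $s_0>1$, its second part is accounted for in $V$ by the identity

$$\log2\cosh\tilde bY+\tfrac{\tilde b^2}4(s_0-1)^2=\tilde\Phi(s_0,Y)-\tfrac{\tilde b^2}2\int_{s_0}^1s\,ds.$$

It remains to bound $\Psi$. Let $\bar\sigma_j$ be the average of $\tanh bh_k$ over group $j$. By Taylor expansion, (9) is at most

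$$\sum_{\text{references}}\log2\cosh bh_k+\log2\cosh\tilde b\Big(h_{\rm probe}+\sum_j\lambda_j\bar\sigma_j\Big)+\frac Cn.\tag{10}$$

Write each drift on a reference field as $b\mu M$, evaluated at the controlled field, plus an excess. Call the excess $e$ on the tree and $e_k$ on the private parts. By Itô's formula, the first sum in (10), minus the costs of these drifts, has mean at most

$$dn\,\Phi(0,0)-\frac n2\mathbb E\|e\|_2^2-\frac12\sum_k\mathbb E\|e_k\|_2^2.$$

By Gronwall's inequality, setting the excesses to zero changes the second term of (10) by at most $C(\|e\|_2+n^{-1}\sum_k\|e_k\|_2)$. Their net gain is thus at most $C/n$.

With zero excesses, $\bar\sigma_j$ averages $n$ conditionally independent variables of mean $M_{v_j}$. Replacing it by $M_{v_j}$ costs $Cn^{-1/2}$. Optimizing the probe's private drift then gives at most $\mathbb E\tilde\Phi(\min(s_0,1),Y)$. This proves (7).

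**Step 2: choice of $f$ and $\lambda$.** Let $U_t=\int^tf\,dM$. Let $\tilde X_t$ be the Parisi diffusion at $\tilde b$, run on the clock $s(t)$ and driven by $\int^tf\,dB$. Write $\tilde M_t=\tilde M(s(t),\tilde X_t)$, and similarly $\tilde\kappa_t,\tilde\gamma_t$. We show that for every $\epsilon'\in(0,1)$ some admissible pair satisfies

$$V\le\mathcal P(\tilde b)+C\epsilon'-c\,\mathcal D,\qquad\mathcal D=\int\tilde\mu(s)\,\mathbb E(U_t-\tilde M_t)^2\,ds(t).\tag{11}$$

For any admissible pair, set

$$A=\tilde M(s_0,Y),\qquad\alpha_t=\mathbb E[A\mid\mathcal F_t],\qquad\pi(v)=\mathbb E[AM_v].$$

By (P2), $\mathbb E(\int\varphi\,dM)^2\le\|\varphi\|_2^2$ for deterministic $\varphi$. Hence there is $g\in L^2(\mathbb T)$, with $\|g\|_2\le1$, such that $\mathbb E[A\int\varphi\,dM]=\int g\varphi$ for all $\varphi$. In particular $\pi(v)=\int_{[0,v]}g$. Expanding a square and using $\mathbb EU_t^2\le s(t)$ gives

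$$\mathbb E\alpha_t^2-s(t)\ge\mathbb E(\alpha_t-U_t)^2+2\int^t(g-f)f.\tag{12}$$

Put $X^\alpha_t=\int^tf\,dB+\tilde b\int_0^t\tilde\mu\alpha\,ds$. Convexity gives

$$\tilde\Phi(s_0,Y)\le\tilde\Phi(s_0,X_1^\alpha)+\tilde bA(Y-X^\alpha_1).$$

Itô's formula and the definition of $\pi$ give

$$\mathbb E\tilde\Phi(s_0,X^\alpha_1)=\tilde\Phi(0,0)+\frac{\tilde b^2}2\int\tilde\mu\,\mathbb E\big\{\alpha^2-[\alpha-\tilde M(s,X^\alpha)]^2\big\}\,ds,$$

$$\mathbb E[A(Y-X_1^\alpha)]=b\int_{\mathbb T}\mu f\pi+\sum_j\lambda_j\pi(v_j)-\tilde b\int\tilde\mu\,\mathbb E\alpha^2\,ds.$$

Therefore

$$\begin{aligned}V\le{}&\mathcal P(\tilde b)-\frac{\tilde b^2}2\int\tilde\mu\,\big\{\mathbb E\alpha^2-s+\mathbb E[\alpha-\tilde M(s,X^\alpha)]^2\big\}\,ds\\&+b\tilde b\int_{\mathbb T}\mu f(\pi-p)+\tilde b\sum_j\lambda_j[\pi(v_j)-u_j].\end{aligned}\tag{13}$$

We now choose $f$ to imitate $g$. Divide each edge of $\mathbb T$ into intervals of length at most $\epsilon'^4$. Let $Tg$ be the average of $g$ on each interval, clipped to $[-1/\epsilon',1/\epsilon']$. Then $\|Tg\|_2\le1$, and for all $t,v$,

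$$\int^t(g-Tg)\,Tg\ge-C\epsilon',\qquad\Big|\int_{[0,v]}(g-Tg)\Big|\le C\epsilon'.\tag{14}$$

Indeed, complete intervals contribute nonnegatively to the first integral, and clipping changes the second by at most $\epsilon'\|g\|_2^2$. There are at most two incomplete intervals, and each contributes $O(\epsilon')$.

Map $(f,\lambda)$ to $(f',\lambda')$ as follows. The function $f'$ is $Tg$ plus a constant on each branch above height $r$, chosen so that $\int_{[0,v_j]}f'=u_j$. The number $\lambda'_j$ is $\lambda_j+u_j-\pi(v_j)$, clipped to $[-\Lambda,\Lambda]$.

Since $q_j-r\ge a$, this continuous map preserves the compact convex set of admissible pairs on the chosen grid. By Brouwer's theorem it has a fixed point. At that point

$$\lambda_j[\pi(v_j)-u_j]=-\Lambda|\pi(v_j)-u_j|,\qquad\|f-Tg\|_2\le C\Delta,$$

where $\Delta=\epsilon'+\sum_j|\pi(v_j)-u_j|$. So (14) gives $\int^t(g-f)f\ge-C\Delta$ and $|\pi-p|\le C\Delta$, with $C$ independent of $\Lambda$.

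Choose $\Lambda$ large enough that the last term of (13) absorbs all errors proportional to $|\pi(v_j)-u_j|$. With (12), we obtain

$$V\le\mathcal P(\tilde b)+C\epsilon'-c\int\tilde\mu\,\mathbb E\big\{(\alpha-U)^2+[\alpha-\tilde M(s,X^\alpha)]^2\big\}\,ds.$$

Gronwall's inequality gives $\sup_t|X_t^\alpha-\tilde X_t|\le C\int\tilde\mu\,|\alpha-\tilde M(s,X^\alpha)|\,ds$. The last integral therefore dominates $c\mathcal D$, which proves (11).

**Step 3: small $\mathcal D$ forces small $\omega$.** Suppose $\mathcal D\le\varepsilon^4$ with $\varepsilon$ small. The function

$$\mathbb E(U_t-\tilde M_t)^2=\int^tf(v)^2\,\mathbb E(\kappa_v-\tilde\kappa_{|v|})^2\,dv\tag{15}$$

is nondecreasing, and $\tilde\mu\ge c$ on $[s_0/2,s_0]$. So (15) is at most $C\varepsilon^3$ whenever $s(t)\le s_0-\varepsilon$. Consequently some point $v$, of height $t$, satisfies

$$s(t)\in[s_0-2\varepsilon,s_0-\varepsilon],\qquad\mathbb E(\kappa_v-\tilde\kappa_t)^2\le C\varepsilon^2.$$

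By (4) and $s(t)\asymp1$, we have $\mathrm{Var}\,\tilde\kappa_t\ge c$. Since $\mathrm{Var}\,\kappa_v\le Ct$, it follows that $t\ge c$.

Choose $t'<t$ with $t-t'+s(t)-s(t')=\varepsilon$, and let $v'$ be the ancestor of $v$ at height $t'$. Taylor expansion gives, with an $L^2$ error $O(\varepsilon)$,

$$\kappa_v-\tilde\kappa_t=\kappa_{v'}-\tilde\kappa_{t'}+\int_{t'<|z|\le t}\big(\gamma_{v'}\mathbf 1_{[v',v]}(z)-\tilde\gamma_{t'}f(z)\big)\,dB_z.$$

The stochastic integral has conditional mean zero given $\mathcal F_{t'}$. Hence

$$\mathbb E(\kappa_{v'}-\tilde\kappa_{t'})^2+\int_{t'<|z|\le t}\mathbb E\big(\gamma_{v'}\mathbf 1_{[v',v]}-\tilde\gamma_{t'}f\big)^2\,dz\le C\varepsilon^2.$$

On this region $\mathbf 1_{[v',v]}+f^2$ integrates to $\varepsilon$. At some $z$ this function is positive and the integrand above is at most $C\varepsilon$ times its value. Both $\mathbb E\gamma_{v'}^2$ and $\mathbb E\tilde\gamma_{t'}^2$ are $\asymp1$ by (4). Thus $z\in[v',v]$, and $\chi=f(z)$ satisfies

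$$|\chi|\asymp1,\qquad\mathbb E(\gamma_{v'}-\chi\tilde\gamma_{t'})^2\le C\varepsilon.$$

Lemma 2 and the bound on (15) now give

$$|b-\tilde b|+\mathbb E[U_{t'}-\mathrm{sgn}(\chi)M_{v'}]^2\le C\varepsilon^c.$$

We have $\mathbb E\kappa_z^2\ge c$ throughout $\mathbb T$, and $s_0-s(t')\le3\varepsilon$. The Itô isometry therefore yields

$$\|f-\mathrm{sgn}(\chi)\mathbf 1_{[0,v']}\|_2\le C\varepsilon^c.$$

If $d=2$, one of the paths $[0,v_j]$ shares length at most $r$ with $[0,v']$. For that path, $|u_j|\le r+C\varepsilon^c$.

In both cases $\omega\le C\varepsilon^c$. Since $\omega$ is bounded, $\mathcal D\ge c\,\omega^C$ for every admissible $f$. Combining this with (7) and (11), and letting $\epsilon'\to0$, proves the proposition. ∎

### C. Temperature chaos and ultrametricity

We call a property of $J$ *typical* if it fails with probability at most $e^{-c\sqrt N}$. By (P1), (2), and Gaussian concentration, a typical sample satisfies

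$$\max|H|\le CN,\qquad|\log Z_b-N\mathcal P(b)|\le CN^{5/6}\quad(b\le\beta).\tag{16}$$

The first bound implies $G_b\le e^{CN|b-b'|}G_{b'}$. It therefore suffices, here and below, to check temperatures on a grid of spacing $1/N$.

An *$\epsilon$-state at $b$* is a vector $m\in[-1,1]^N$ with $R(m,m)\ge2a$, for which some probability measure $\nu\le e^{\epsilon N}G_b$ satisfies

$$\nu\{x:|R(x-m,y)|>\theta\}\le\theta^2\qquad\text{for every }y\in[-1,1]^N.\tag{17}$$

**Proposition 4.** *There is $\varkappa\in(0,1)$ with the following property. Let $\epsilon\ge\theta$ be a fixed negative power of $N$. For a typical sample and each $\tilde b\in[\beta_{\min},\beta]$, there is an exceptional set of $G_{\tilde b}$-mass at most $e^{-2\epsilon N}$. For every configuration $y$ outside it, every $b\in\mathcal I$, and all $\epsilon$-states $m,m'$ at $b$:*

*(a) If $|R(y,m)|\ge q_0/2$, then $|b-\tilde b|\le\epsilon^\varkappa$.*

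*(b) If $u=\min\{|R(y,m)|,|R(y,m')|,a\}\ge q_0/2$, then $|R(m,m')|\ge u-\epsilon^\varkappa$.*

*Proof.* Suppose $y$ violates (a) or (b). By spin reversal we may assume $R(m,m')\ge0$. The overlaps of $y$ and the one or two states then form a pattern with $\omega\ge\epsilon^\varkappa$.

Draw $n=\lceil\epsilon^{-1/2}\rceil$ independent configurations from the measure of each state. By (17), they and $y$ match the pattern within $2\theta$ with probability at least $1-Cn^2\theta^2\ge1/2$.

Round the pattern and the temperatures to a grid of spacing at most $1/N$. The violating configurations assigned to one grid point have total mass at most

$$e^{Cn}\,e^{dn\epsilon N}\,\frac{Z^*}{Z_b^{dn}Z_{\tilde b}}.$$

As a function of $J$, $\log Z^*$ is $Cn\sqrt N$-Lipschitz. It exceeds its mean by $\epsilon N$ with probability at most $e^{-c\epsilon^3N}$. Otherwise, Proposition 3 and (16) bound the displayed mass by

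$$\exp\{N(C\epsilon^{1/4}-c\,\epsilon^{C\varkappa})\}.$$

For small $\varkappa$ this is at most $e^{-3\epsilon N}$. There are only polynomially many grid points, so a union bound completes the proof. ∎

### D. Decomposition into states

**Lemma 5.** *For a typical sample and every $b\in\mathcal I$, configuration space splits into cells and a remainder of $G_b$-mass at most $e^{-c\theta N}$. Each cell $D$ has $G_b(D)\ge e^{-\theta N}$. It has a center $m$ that is a $\theta$-state with $\nu=G_b(\cdot\mid D)$, and $R(x,m)\ge a$ for all $x\in D$.*

*Proof.* Put $L=\theta N/2$. It suffices to find a cell inside any set $D_0$ with $G_b(D_0)\ge e^{-\xi L/16}$, since cells can then be removed one at a time.

Let $m_E$ be the Gibbs barycenter of a set $E$. Choose a nonempty $D_1\subset D_0$ maximizing

$$R(m_E,m_E)+L^{-1}\log G_b(E)\qquad\text{over }E\subset D_0.$$

Write $m=m_{D_1}$ and $\nu=G_b(\cdot\mid D_1)$. Maximality gives

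$$G_b(D_1)\ge e^{-\xi L/16-LR(m,m)},\qquad\nu(E)\le e^{-L[R(m_E,m_E)-R(m,m)]}\quad(E\subset D_1).\tag{18}$$

*Concentration.* For $y\in[-1,1]^N$, split $D_1$ into $E=\{R(x-m,y)>\theta\}$ and its complement. The $\nu$-weighted average of the self-overlaps of the two barycenters exceeds $R(m,m)$ by at least $\nu(E)\theta^2$. By (18), that excess is at most $(\log2)/L$. Hence

$$\nu\{|R(x-m,y)|>\theta\}\le2/(L\theta^2).\tag{19}$$

*Size of the center.* Suppose $R(m,m)<2a$. For a configuration $y$ and $u>0$, the barycenter of $\{R(x,y)\ge u\}$ has self-overlap at least $u^2$. So (18) gives $\nu\{|R(x,y)|\ge u\}\le2e^{-L(u^2-2a)}$. Integrating this tail,

$$\iint e^{LR(x,y)^2/2}\,d\nu\,d\nu\le3e^{aL}.$$

Let $H'$ be an independent copy of $H$, and let $S=\int e^{\sqrt{L/N}H'}d\nu$. Its mean over $H'$ is $e^{L/4}$. By the Paley-Zygmund inequality, $S$ exceeds half its mean with probability at least $e^{-aL}/12$. Since $\log S$ is $\sqrt{L/2}$-Lipschitz, Gaussian concentration gives

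$$\mathbb E'\log S\ge L\big(\tfrac14-\sqrt a-o(1)\big).$$

With (18) and the definition of $a$, this implies

$$\mathbb E'\log\int e^{\sqrt{L/N}H'}dG_b\ge L\big(\tfrac14-\tfrac\xi8-o(1)\big).$$

On the other hand, $bH+\sqrt{L/N}H'$ is an SK Hamiltonian at inverse temperature $(b^2+L/N)^{1/2}$. By (P1), (16), and concentration in $J$, the same quantity is typically at most

$$N\big[\mathcal P\big((b^2+L/N)^{1/2}\big)-\mathcal P(b)\big]+CN^{5/6}\le L\big(\tfrac14-\tfrac\xi4+o(1)\big).$$

This typical event does not involve $D_0$. The two bounds contradict each other, so $R(m,m)\ge2a$.

Finally take $D=\{x\in D_1:R(x,m)\ge a\}$. By (19), $\nu(D)\ge1/2$. The required mass and concentration now follow from (18) and (19). ∎

### E. Confinement of the replicas

Fix a typical sample and a ladder. Put

$$\delta=\theta^\varkappa,\qquad\eta=\delta^{\varkappa/2}+\theta,\qquad\ell_0=2^{\lfloor\eta^{-1/2}\rfloor}.$$

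Call $x$ *$k$-good* if it avoids the exceptional sets of Proposition 4 for $\tilde b=\beta_k$ and $\epsilon\in\{\theta,\sqrt\delta\}$. If $\beta_k\in\mathcal I$, we also require that $x$ lie in a cell for $\beta_k$, and we denote the center of that cell by $m_k(x)$. The configurations that are not $k$-good have $G_{\beta_k}$-mass at most $e^{-c\theta N}$.

The exceptional sets occupy at most a fraction $2e^{-\theta N}$ of any cell. By (17), each cell therefore contains a *representative* of its center: a good configuration whose overlaps with two prescribed vectors are within $\theta$ of those of the center.

Centers from rungs with $\beta-\beta_k\le2\delta$ are $\sqrt\delta$-states at $\beta$, since $\theta+C\delta\le\sqrt\delta$. Take three such centers, and apply Proposition 4(b) to a representative of $m'$. This gives

$$|R(m,m'')|\ge u-\eta\quad\text{if}\quad u=\min\{|R(m,m')|,|R(m',m'')|,a\}\ge q_0.\tag{20}$$

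**Lemma 6.** *Let $x_0,\dots,x_\ell$ be configurations, with $\ell\le\ell_0$, such that consecutive ones differ in at most one spin. Suppose that $x_i$ is $k_i$-good and $k_0=K$. Then for all $i$,*

$$\beta-\beta_{k_i}\le\delta,\qquad|R(m_K(x_0),m_{k_i}(x_i))|\ge3q_0.$$

*Proof.* Write $m^i=m_{k_i}(x_i)$ and use induction on $i$. We have $R(x_i,m^{i-1})\ge a-2/N$. Proposition 4(a), with $\epsilon=\theta$, gives $|\beta_{k_i}-\beta_{k_{i-1}}|\le\delta$. Thus $\beta-\beta_{k_i}\le2\delta$, the center $m^i$ exists, and (20) applies to $m^0,\dots,m^i$.

Proposition 4(b), with $y=x_j$, gives $|R(m^{j-1},m^j)|\ge a-\eta$ for $j\le i$. Halving the index interval repeatedly and using (20), we find

$$|R(m^j,m^{j'})|\ge a-(p+1)\eta\qquad\text{for }j,j'\le i,\quad|j-j'|\le2^p\le\ell_0.$$

The loss is thus only logarithmic in the length of the path. In particular $|R(m^0,m^i)|\ge a-2\sqrt\eta\ge3q_0$.

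Finally, $m^0$ is a $\theta$-state at $\beta$. Applying Proposition 4(a) to it and to a representative of $m^i$ restores the bound $\beta-\beta_{k_i}\le\delta$. ∎

*Proof of part (i).* Choose the exponent in $\Theta$ so small that $\ell_0\ge\Theta^{20}$ and $N^{-c}\ge\delta$. We also require that the atypical samples, and the non-good configurations on each rung, have probability at most $\Theta^{-20}$.

A run of $\Theta$ sweeps contains at most $\Theta^3$ elementary moves per ladder, and each move preserves equilibrium. By a union bound, with probability at least $1-\Theta^{-10}$ every replica in both ladders is good for its current rung throughout the run. Lemma 6, applied to the replica that starts on rung $K$, proves (i). ∎

### F. Autocorrelation time of the overlap

Exchanges alone can change $q$, so confinement does not yet bound its autocorrelation time. We construct a variable that is unchanged by exchanges, changes very slowly under spin flips, and is correlated with $|q|$.

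*Proof of part (ii).* Write $G=G_\beta$ and $\rho=\rho_J$. For $K$-good $x,x'$, put $[x,x']=|R(m_K(x),m_K(x'))|$. By (17), two independent samples from $G$ are $K$-good and satisfy

$$\big||R(x,x')|-[x,x']\big|\le2\theta,\tag{21}$$

except with probability $3\theta^2$.

Since $1-I_J(2q_0)\ge\rho$, there is a $K$-good $x_*$ such that

$$S_1=\{x\ K\text{-good}:[x,x_*]\ge1.9q_0\}\quad\text{has}\quad G(S_1)\ge\rho/2.$$

Let $S_2=\{x\ K\text{-good}:[x,x_*]\le1.1q_0\}$. By (20), a pair with $[x,x']\le q_0+2\theta$ has at least one member in $S_2$. Since $I_J(q_0)\ge\rho$, it follows that $G(S_2)\ge\rho/4$.

Form a graph on the configurations that are good for at least one rung, joining those that differ in one spin. Using distance in this graph, define

$$\varphi_i(x)=\big(1-\mathrm{dist}(x,S_i)/\ell_0\big)_+,$$

and set $\varphi_i=0$ off the graph.

For $K$-good $x$, Lemma 6 and (20) show that $\varphi_1(x)>0$ implies $[x,x_*]\ge1.8q_0$. Likewise $\varphi_2(x)>0$ implies $[x,x_*]\le1.2q_0$. One more use of (20) gives

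$$[x,x']\ge1.7q_0\ \text{ if }\varphi_1(x)\varphi_1(x')>0,\qquad[x,x']\le1.3q_0\ \text{ if }\varphi_1(x)\varphi_2(x')>0.$$

Both product weights have $G\otimes G$-mean at least $\rho^2/8$, which is much larger than $\theta^2$. By (21), the two weighted averages of $|q|$ differ by at least $0.4q_0-o(1)$. At least one of them is therefore $0.1q_0$ or more away from the equilibrium mean $\langle|q|\rangle$. With $O=|q|-\langle|q|\rangle$, some $i\in\{1,2\}$ satisfies

$$\big|\langle O\,\varphi_1(x)\varphi_i(x')\rangle\big|\ge q_0\rho^2/80.\tag{22}$$

Let $x_k$ be the configuration on rung $k$ of the first ladder, and set

$$F=\sum_{k\le K}\varphi_1(x_k)-\sum_{k<K}\int\varphi_1\,dG_{\beta_k}.$$

Define $F'$ in the same way from $\varphi_i$ and the second ladder, and put $\Xi=FF'$. The rungs are independent in equilibrium. Hence $\langle\Xi^2\rangle\le4K^2$, and $\langle O\Xi\rangle$ equals the average in (22).

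Exchanges leave $\Xi$ unchanged. A spin flip between good configurations changes it by at most $K/\ell_0$, and $|\Xi|\le K^2$ always. The union bound from part (i) therefore gives

$$\langle|\Xi_t-\Xi_0|\rangle\le\Theta^{-5}\qquad(t\le\Theta).$$

By stationarity, the time average $\bar O$ over $W\le\Theta$ sweeps satisfies

$$|\langle\bar O\,\Xi_0\rangle|\ge q_0\rho^2/80-\Theta^{-5}\ge c\rho^2.$$

Cauchy-Schwarz gives $\langle\bar O^2\rangle\ge c\rho^4/K^2$. Since $\mathrm{Var}|q|\le1$, Eq. (1) yields (3). ∎

*Proof of the Corollary.* Let $E$ be $[0,q_0)$ or $(2q_0,1]$. Since $2q_0<a<\xi\le q_{\rm EA}$, (P2) gives $\mu_\beta(E)>0$. By (P3), the probability that none of $S_{12},\dots,S_{1,n+1}$ lies in $E$ is asymptotically at most

$$\prod_{k=1}^n\big(1-\mu_\beta(E)/k\big),$$

which tends to zero as $n\to\infty$. In a sample that gives $E$ weight below $1/(2n)$, this event has probability at least $1/2$. Hence $\mathbb P(\rho_J<N^{-1/16})\to0$. Now take $W=\lfloor\Theta\rfloor$ in (3), and use $\tau^{|q|}_{\rm int}\ge\tau_W-1/2$ in the reversible case. ∎

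## IV. CONCLUSIONS

In the mean-field spin glass, the link between overlap distributions and autocorrelation times observed in Ref. [3] takes the form of the inequality (3) for individual samples. Almost all large samples have a broad overlap distribution, so their equilibrium autocorrelation time exceeds every power of $N$ at every temperature below the transition. No polynomial ladder or exchange rule removes the slowdown, because the cold replicas cannot reach the temperatures at which they would decorrelate.

The theorem concerns the SK model. We do not prove it on the cubic lattice, where the existence of a spin-glass phase is itself not rigorously established. The exponent $c$ is small and not optimized, so the bound gives no numerical information at simulated sizes. It is a lower bound only, and it does not say that a narrow overlap distribution makes a sample fast. Finally, moves that change many spins at once, such as those of Ref. [22], lie outside the theorem.

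## APPENDIX: A UNIFORM FINITE-SIZE BOUND

We prove (2) by the method of Ref. [8], keeping the constants uniform in $b$.

Let $k=\lceil N^{1/6}\rceil$ and $w=1/(k+1)$. Take independent standard Gaussian vectors $z_0,\dots,z_k\in\mathbb R^N$ and numbers $\Delta_i\ge k^{-2}$. Put $h_j=\sum_{i\le j}\sqrt{\Delta_i}\,z_i$, and define

$$F_k=\log\sum_xe^{\sqrt tH(x)+h_k\cdot x},\qquad F_{j-1}=\frac1{jw}\log\mathbb E_{z_j}e^{jwF_j}.$$

Each $F_j$ is a convex function of $(J,h_j)$. Give $(J,z,x)$ the probability density

$$\exp\Big(\sqrt tH(x)+h_k\cdot x-w\sum_{j=0}^kF_j\Big)$$

with respect to Gaussian measure times counting measure.

Differentiating the recursion shows that $m_j=\nabla_{h_j}F_j$ is the mean of $x$ given $(J,z_0,\dots,z_j)$. It also shows that $\nabla_{h_j}^2F_j$ dominates $w$ times the conditional covariance. Let $R_j$ be the overlap of $x$ with a conditionally independent copy. Put $A_j=R(x,m_j)$ and $r_j=\mathbb EA_j=\mathbb ER_j$. Since $m_j$ is a martingale,

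$$0\le r_0\le\dots\le r_k\le1,\qquad\mathbb E(A_{j+1}-A_j)^2\le r_{j+1}-r_j.$$

Given $x$, the law of $(J,z)$ is a log-concave tilt of a standard Gaussian. By gauge symmetry, $\mathbb E[x\cdot z_j\mid x]$ does not depend on $x$. The Brascamp-Lieb inequality therefore gives $\mathrm{Var}(x\cdot z_j)\le N$.

For $j<k$, integrate by parts in $h_j$ along $x$, holding the other $h_i$ fixed. For smooth $\varphi$ with $|\varphi|\le1$, this gives

$$N^{-1}\mathbb E[x\cdot\nabla_{h_j}\varphi]=w\,\mathrm{Cov}(\varphi,A_j)+O(kN^{-1/2}).$$

For $\varphi=A_{j+1}$ the left side vanishes, so $\mathrm{Var}A_j\le r_{j+1}-r_j+C/k$. For $\varphi=A_j$ the left side is at least $w\,\mathbb E(R_j-A_j)^2$, so $\mathrm{Var}R_j\le2\,\mathrm{Var}A_j+C/k$. Summing, and using $\mathrm{Var}R_k\le1$,

$$w\sum_{j=0}^k\mathrm{Var}R_j\le C/k.$$

For $\mathcal F=\mathbb EF_0/N$, Gaussian differentiation gives

$$\partial_t\mathcal F=\tfrac14\Big(1-w\sum_j\mathbb ER_j^2\Big),\qquad\partial_{\Delta_i}\mathcal F=\tfrac12\Big(1-w\sum_{j\ge i}r_j\Big).$$

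Start at $t=b^2$ with $\Delta_i=k^{-2}$. Follow a solution of $d\Delta_i/dt=-(r_i-r_{i-1})$, where $r_{-1}=0$, down to $t=0$. The right side is bounded and continuous, and the $\Delta_i$ do not decrease in this direction. Along the solution,

$$\frac{d\mathcal F}{dt}\ge\frac14-\frac{r_k}2+\frac w4\sum_jr_j^2-\frac Ck.$$

Let $\bar r_j$ be the time average of $r_j$. Integrate, apply Jensen's inequality, and remove the initial variances $k^{-2}$ at both ends at a cost $C/k$. The result is

$$\frac1N\mathbb E\log Z_b\ge\mathcal F\big|_{t=0,\ \Delta_i=b^2(\bar r_i-\bar r_{i-1})}+b^2\Big(\frac14-\frac{\bar r_k}2+\frac w4\sum_j\bar r_j^2\Big)-\frac Ck.$$

Apart from $-C/k$, the right side is the Parisi functional of the measure $w\sum_j\delta_{\bar r_j}$. That is at least $\mathcal P(b)$, which proves (2). ∎
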